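\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sing}{\mathcal{S}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[H\"older domains via volume balance]{Characterizing H\"older domains and their singular counterparts via volume balance}
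\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two disjoint open sets in $\R^n$, each of which fills half of every ball of radius $r$ centered on their boundaries, up to a relative error $O(r^\alpha)$. We show that they are separated by a $C^{1,\alpha}$-manifold as soon as the smaller of their rescaled spherical Dirichlet eigenvalues stays uniformly below $2n$. The exponent and the threshold are both sharp. We also show that the bound $\varepsilon_n\lesssim r^\alpha$ on the Carleson coefficient implies $C^{1,\alpha}$ regularity for arbitrary open sets. This answers a question of Casey, Engelstein and Toro, and removes Ahlfors regularity from a theorem of Tolsa and Wang.

We then describe the boundary under the volume condition alone. Outside a closed set where the two phases mix completely, every point has a unique blow-up, which is the nodal set of a harmonic polynomial, and the singular set is $(n-2)$-rectifiable with locally finite measure.
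\end{abstract}

\maketitle

\section{Introduction}

How much must one know about the trace of a domain on the spheres centered at its boundary in order to conclude that the boundary is smooth? We show that nearly all of the necessary information is carried by volume. The question originates with Carleson's $\varepsilon$-function, which records how far a Jordan curve is from cutting a circle into two half circles \cite{Bi87}. Jaye, Tolsa and Villa \cite{JTV21} proved that its square integrability detects tangent points, and Fleschler, Tolsa and Villa \cite{FTV23,FTV24} extended this to higher dimensions.

Throughout, $n\ge2$, and a \emph{pair} consists of disjoint open sets $\Omega_1,\Omega_2\subset\R^n$ whose \emph{boundary} $\Gamma:=\partial\Omega_1\cup\partial\Omega_2$ is nonempty. Put $V_i(x,r)=\Omega_i\cap\partial B(x,r)$ and $\sigma_n=\HH^{n-1}(\Sph)$. Let $\lambda_1$ denote the first Dirichlet eigenvalue, with $\lambda_1(\emptyset)=\infty$. Two functions have been used to compare $V_1,V_2$ with opposite hemispheres:
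\begin{align*}
\lambda(x,r)&=\sum_{i=1,2}\big|r^2\lambda_1(V_i(x,r))-(n-1)\big|,\\
\varepsilon_n(x,r)&=r^{1-n}\inf_{H^\pm}\HH^{n-1}\big((H^+\setminus\Omega_1)\cup(H^-\setminus\Omega_2)\big),
\end{align*}
where $H^\pm$ range over opposite open hemispheres of $\partial B(x,r)$.

Casey, Engelstein and Toro \cite[Theorem 1]{CET26} proved that if $\lambda(x,r)\lesssim r^\alpha$ on $\Gamma$, then $\Gamma$ is a $C^{1,\beta}$-manifold for some $\beta>0$. They asked for the optimal $\beta$, and whether $\lambda$ can be replaced by $\varepsilon_n$. Tolsa and Wang \cite[Theorem 1.1]{TW26} proved that a bounded open set \emph{with Ahlfors regular boundary} is of class $C^{1,\alpha}$ if and only if $\varepsilon_n(x,r)\lesssim r^\alpha$.

Both theorems assume that the shape of $V_i(x,r)$ approaches that of a hemisphere at a power rate. We do not assume that it approaches a hemisphere at all. Define
\[
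\delta(x,r)=\max_{i=1,2}\Big(\frac12-\frac{|\Omega_i\cap B(x,r)|}{|B(x,r)|}\Big),
\qquad
\mu(x,r)=r^2\min_{i=1,2}\lambda_1(V_i(x,r)).
\]
The only quantity required to decay is $\delta$, which sees nothing but two volumes.

\begin{theorem}\label{t:main}
Let $\Omega_1,\Omega_2$ be a pair, $\alpha\in(0,1)$ and $M,r_0>0$. Suppose that
\begin{equation}\label{e:bal}
\delta(x,r)\le Mr^\alpha\qquad\text{for all }x\in\Gamma,\ 0<r\le r_0,
\end{equation}
and that one of the following two conditions holds:
\begin{align}
\mu&\le\Lambda\quad\text{on }\Gamma\times(0,r_0],\text{ for some }\Lambda<2n;\tag{S}\label{e:S}\\
\varepsilon_n&\le\sigma_n/7\quad\text{on }\Gamma\times(0,r_0].\tag{E}\label{e:E}
\end{align}
Then $\Omega_2=\R^n\setminus\overline{\Omega_1}$, and $\partial\Omega_1=\partial\Omega_2$ is a $C^{1,\alpha}$-manifold of dimension $n-1$.
\end{theorem}

The exponent cannot be improved, and the statement is false for $\Lambda=2n$ (Examples \ref{ex:exp} and \ref{ex:cones}). Both of the questions from \cite{CET26} are answered by a special case.

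\begin{maincor}\label{c:main}
Let $\alpha\in(0,1)$. If a pair satisfies $\lambda(x,r)\lesssim r^\alpha$ for all $x\in\Gamma$ and $r\le r_0$, or satisfies $\varepsilon_n(x,r)\lesssim r^\alpha$ for all such $x,r$, then the conclusion of Theorem \ref{t:main} holds. When $\Gamma$ is compact, that conclusion implies both bounds for some $r_0>0$.
\end{maincor}

Theorem \ref{t:main} follows from a linear estimate which needs no decay. Let $\Theta(x,r)$ be the least $\eta\ge0$ for which there is a unit vector $\nu$ with
\begin{equation}\label{e:Theta}
\begin{aligned}
\{y\in B(x,r):(y-x)\cdot\nu>\eta r\}&\subset\Omega_1,\\
\{y\in B(x,r):(y-x)\cdot\nu<-\eta r\}&\subset\Omega_2.
\end{aligned}
\end{equation}
Up to a constant, $\Theta$ dominates the bilateral $\beta$-number of $\Gamma$. Call $\omega\geq 0$ a \emph{$\gamma$-modulus} if $\omega(r)$ is nondecreasing and $r^{-\gamma}\omega(r)$ is nonincreasing.

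\begin{theorem}\label{t:flat}
Given $\Lambda<2n$ and $\gamma\in(0,1)$, there are $\delta_0,C>0$, depending only on $n,\Lambda,\gamma$, with the following property. Suppose a pair satisfies \eqref{e:S} or \eqref{e:E}, and $\delta(x,r)\le\omega(r)\le\delta_0$ on $\Gamma\times(0,r_0]$ for a $\gamma$-modulus $\omega$. Then
\[
\Theta(x,r)\le C\big(\omega(r)+(r/r_0)^\gamma\big)\qquad\text{for all }x\in\Gamma,\ 0<r\le r_0.
\]
\end{theorem}

Constant $\omega$ is allowed. Thus uniform smallness of $\lambda$ or of $\varepsilon_n$ already makes $\Gamma$ Reifenberg flat at small scales, with a linear bound on the constant.

Our last theorem describes what happens when \eqref{e:S} and \eqref{e:E} are dropped. Write
\[
u=\mathbf 1_{\Omega_1}-\mathbf 1_{\Omega_2},\qquad u_{x,r}(y)=u(x+ry),\qquad \Gamma_{x,r}=(\Gamma-x)/r.
\]
Closed sets are said to converge when their distance functions converge locally uniformly.

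\begin{theorem}\label{t:structure}
Suppose a pair satisfies \eqref{e:bal} with $\alpha\in(0,1)$. There is an upper semicontinuous function $d:\Gamma\to\{1,2,\dots,\infty\}$ whose level sets $\Gamma_d$ have the following properties.
\begin{enumerate}
\item[(i)] If $x\in\Gamma_d$ and $d<\infty$, there is a homogeneous harmonic polynomial $P_x$ of degree $d$ such that, as $r\to0$, we have $u_{x,r}\to\sign P_x$ in $L^1_{\rm loc}$, $\Gamma_{x,r}\to\{P_x=0\}$, and
\[
r^2\lambda_1(V_i(x,r))\longrightarrow d(d+n-2),\qquad i=1,2.
\]
For every $\beta<\alpha$, we have $P_x(y-x)=O(|y-x|^{d+\beta})$ as $y\to x$ in $\Gamma$.
\item[(ii)] $\Gamma_1$ is open and dense in $\Gamma$, and is a $C^{1,\alpha}$-manifold.
\item[(iii)] The set $\Sing=\bigcup_{2\le d<\infty}\Gamma_d$ is covered by countably many $(n-2)$-dimensional Lipschitz graphs. If $K\subset\Gamma\setminus\Gamma_\infty$ is compact, $x\in K$ and $0<\rho\le r\le1$, then $\Sing\cap K\cap B(x,r)$ is covered by $C_K(r/\rho)^{n-2}$ balls of radius $\rho$. In particular $\HH^{n-2}(\Sing\cap K)<\infty$. Moreover $\HH^{n-1}(K\cap B(x,r))\le C_Kr^{n-1}$.
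\item[(iv)] A point $x\in\Gamma$ lies in $\Gamma_\infty$ if and only if $u_{x,r}\to0$ weak-$*$ in $L^\infty$. The set $\Gamma_\infty$ is empty if $\mu$ is bounded on $\Gamma\times(0,r_0]$, and also if $\Omega_1$ satisfies the interior corkscrew condition.
\item[(v)] If $\Omega_1$ is a uniform domain, then $\Gamma=\Gamma_1$ when $n\le3$, and $\Gamma\setminus\Gamma_1$ is covered by countably many $(n-4)$-dimensional Lipschitz graphs when $n\ge4$.
\end{enumerate}
\end{theorem}

Here the corkscrew condition asks that $\Omega_1\cap B(x,r)$ contain a ball of radius $cr$ for all $x\in\partial\Omega_1$ and small $r$. A domain is uniform if any two of its points $a,b$ are joined in it by a curve of length at most $C|a-b|$ whose points $z$ satisfy $\min(|z-a|,|z-b|)\le C\dist(z,\partial\Omega_1)$.

Part (i) explains the threshold in \eqref{e:S}: volume balance quantizes the limiting eigenvalues, and $2n$ is the first admissible value after $n-1$. The dimensions $n-2$ and $n-4$ are attained. The set $\Gamma_\infty$ has to be excluded from (iii), since it can have Hausdorff dimension $n$ (Example \ref{ex:diffuse}).

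\begin{remark}
We do not claim that the constant $1/7$ in \eqref{e:E} is optimal, and we do not know whether $\beta=\alpha$ is allowed in (i) when $d\ge2$. We do not treat $\alpha=1$, which is covered for $\varepsilon_2$ and Ahlfors regular planar boundaries in \cite{TW26}.
\end{remark}

\subsection{Related literature}
Higher regularity from Carleson's function was first obtained by Casey \cite{Ca24}, for Jordan domains. Carleson measure conditions on Ahlfors regular boundaries are studied in \cite{CTV25}. The closest works to ours are \cite{CET26} and \cite{TW26}. By combining the two, Tolsa and Wang showed that $\Gamma$ is $C^{1,\alpha}$ when the Friedland--Hayman deficit $a(x,r)$ is $O(r^{2\alpha})$. This is contained in Corollary \ref{c:main}, because $\varepsilon_n^2\lesssim a$ by \cite{FTV24}. For Lipschitz graphs of small slope, they already obtain the sharp exponent by testing an imbalance of area against radial kernels. They then use Littlewood--Paley theory, and Ahlfors regularity is needed to reduce to that case. We use neither a parametrization nor a measure on $\Gamma$.

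Smooth domains with $\delta\equiv0$ are the subject of a classical problem of Cimmino. Nitsche \cite{Ni95} showed that in $\R^3$ the only such surfaces are the plane and the helicoid; see also \cite{MPS06,BS25}. Theorem \ref{t:structure} is related to that problem as the regularity theory of asymptotically optimally doubling measures \cite{DKT01,PTT09} is related to the theorem of Kowalski and Preiss \cite{KP87}. The form of its conclusion is modeled on the two-phase problem for harmonic measure \cite{KT06,BET17,BET20}. There the harmonic polynomials are limits of Green functions, whereas \eqref{e:bal} involves no differential equation.

Several ideas below are borrowed. Gaussian averages were used to place a limiting boundary inside an analytic variety in \cite{JTV21,FTV23}. That the first nonzero moment polynomial is harmonic is familiar from the work of Lin and Pinkus and of Agranovsky and Quinto on spherical means; see \cite{AQ96}. Lemma \ref{l:improve} is an improvement of flatness in the sense of De Giorgi; compare \cite{CRS10} for nonlocal minimal surfaces. The scheme of pinching, cone splitting and induction on the degree follows Naber and Valtorta \cite{NV17}.

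\subsection{Strategy of the proof}
If $\phi$ is a radial kernel, then $\phi*u$ is smooth however rough $\Gamma$ may be, and by \eqref{e:bal} it nearly vanishes on $\Gamma$. We use it as an approximate defining function. Theorem \ref{t:main} is proved in two steps.
\begin{enumerate}
\item[(a)] (One flat scale) Limits of rescalings of $u$ are either zero or exactly balanced. An almost orthogonality argument for spheres with different centers excludes zero. The tangent cones of an exactly balanced pair are nodal sets of harmonic polynomials, and \eqref{e:S} or \eqref{e:E} forces degree one.
\item[(b)] (All smaller scales) At a flat scale, a reparametrization of $\phi*u$ is close in $C^2$ to a linear function. Taylor's formula then improves the flatness, with an error linear in $\delta$.
\end{enumerate}
For Theorem \ref{t:structure} we use higher Taylor polynomials of the Gaussian average. They take the place of a monotonicity formula: they show that the degree cannot increase as the scale decreases, and that the approximating cone barely moves while the degree is constant.

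\subsection{Outline of the article}
Section \ref{s:prelim} compares $\delta$ with $\lambda$ and $\varepsilon_n$ and gives the examples. Section \ref{s:analytic} contains step (a) and the uniqueness of blow-ups. Section \ref{s:geometric} contains step (b) and the estimate for the singular set, and ends with the proofs of the theorems. Sections \ref{ss:degree} and \ref{ss:singular} are needed only for Theorem \ref{t:structure}.

\section{Examples and Preliminaries}\label{s:prelim}

We write $B_r=B(0,r)$ and identify a pair with its function $u$. A pair is \emph{balanced} if $\delta(x,r)=0$ for all $x\in\Gamma$ and $r>0$.

\begin{lemma}\label{l:basic}
If $\delta\le1/8$ on $\Gamma\times(0,r_0]$ for some $r_0>0$, then $\Gamma=\partial\Omega_1=\partial\Omega_2$, $|\Gamma|=0$, and $\R^n$ is the disjoint union of $\Omega_1$, $\Omega_2$ and $\Gamma$.
\end{lemma}

\begin{proof}
The sets $\Omega_i$ are open and disjoint, so neither meets $\Gamma$. Each fills at least $3/8$ of every small ball centered on $\Gamma$. Hence $\Gamma=\partial\Omega_i$, and $\Gamma$ contains no point of Lebesgue density one. If $z\notin\Omega_1\cup\Omega_2\cup\Gamma$, then $B(z,\dist(z,\Gamma))$ misses $\Omega_1\cup\Omega_2$ and has density $1/2$ at a point of $\Gamma$. This is impossible because $1/2+3/4>1$.
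\end{proof}

The lemma applies to all pairs in Sections \ref{s:analytic} and \ref{s:geometric}. For such pairs $u$ is locally constant off $\Gamma$, with values $\pm1$, and $\delta(x,r)=\frac12|\fint_{B(x,r)}u|$. A radially nonincreasing kernel $\phi$ of integral one is an average of the functions $|B_t|^{-1}\mathbf 1_{B_t}$ against a probability measure $p_\phi$. Therefore
\begin{equation}\label{e:kernel}
|(\phi*u)(x)|\le2\int_0^\infty\delta(x,t)\,dp_\phi(t).
\end{equation}

\subsection{Relationship to the spherical functions}

\begin{lemma}\label{l:compare}
Let $m\ge0$. Suppose that $\varepsilon_n(x,s)\le m$ for all $s\le r$, or that $s^2\lambda_1(V_i(x,s))\le n-1+m$ for $i=1,2$ and all $s\le r$. Then $\delta(x,r)\le C(n)m$.
\end{lemma}

\begin{proof}
By polar coordinates, it suffices to show that $s^{1-n}\HH^{n-1}(V_i(x,s))\ge\sigma_n/2-Cm$. In the first case this is immediate. In the second, take $x=0$, $s=1$, and assume that $V_i$ has the area of a cap $\{\xi_n>t\}$ with $0<t<1$. On this cap, $w=\xi_n-t$ is positive and
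\[
-\Delta_{\Sph}w=(n-1)\xi_n\ge\frac{n-1}{1-t}\,w.
\]
So the first eigenvalue of the cap is at least $(n-1)(1+t)$. Caps minimize $\lambda_1$ among open sets of given area (see \cite{FH76}), and we conclude that $t\le m$.
\end{proof}

\begin{example}[The exponent]\label{ex:exp}
Suppose $\Theta(x,2r)\lesssim r^\alpha$ and $r$ is small. Then $V_1(x,r)$ lies between two concentric caps of angular radii $\pi/2\pm Cr^\alpha$, and $V_2(x,r)$ lies between the antipodal caps. Hence $\varepsilon_n(x,r)\lesssim r^\alpha$. Also $\lambda(x,r)\lesssim r^\alpha$, by domain monotonicity and the smooth dependence of the eigenvalue of a cap on its radius. This applies to the two sides of any compact $C^{1,\alpha}$ hypersurface, which need not be $C^{1,\beta}$ for any $\beta>\alpha$.
\end{example}

\begin{example}[Balanced cones]\label{ex:cones}
If $|u|=1$ a.e.\ and each point of $\Gamma$ is fixed by an isometry exchanging $\Omega_1$ and $\Omega_2$, then the pair is balanced. This is the case for
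\[
u=\sign\operatorname{Im}(x_1+ix_2)^d\qquad\text{and}\qquad u=\sign(x_1^2+x_2^2-x_3^2-x_4^2).
\]
For the first, use reflections. For the second, use $(a,b)\mapsto(O^{-1}b,Oa)$ on $\R^2\times\R^2$, with $O$ orthogonal. The first has a singular set of dimension $n-2$ when $d\ge2$. In the second, $\Omega_1$ is uniform and the singular set has dimension $n-4$.

For $u=\sign(x_1x_2)$ and $x\in\Gamma$, each $V_i(x,r)$ contains a quarter sphere, whose first eigenvalue is $2n/r^2$. Thus $\delta\equiv0$ and $\mu\le2n$, although $\Gamma$ is not a manifold.
\end{example}

\begin{example}[Complete mixing]\label{ex:diffuse}
Let $K\subset\R$ be a nonempty compact null set. Put $\rho=\min(1,\dist(\cdot,K))$ and $N=\frac{1+\alpha}{1-\alpha}$. Let $\varphi$ be a primitive of $\rho^{-N}$ on each component of $\R\setminus K$. Define $v=\sign\sin\varphi$ off $K$, $v=0$ on $K$, and $u(x)=v(x_1)$. We claim that \eqref{e:bal} holds.

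With $S=\dist(\cdot,2\pi\mathbb Z)$, the function $w=\rho^NS(\varphi)$, extended by zero to $K$, is Lipschitz and satisfies $w'=v+O(\rho^{N-1})$ a.e. Let $v(t)=0$, $r\le1$, $\rho_0=\rho(t)$ and $I=r^{-1}|\int_{t-r}^{t+r}v|$. If $\rho_0\le2r$, then $I\lesssim r^{N-1}\le r^\alpha$. If $r\le c\rho_0^N$ with $c$ small, then $I=0$. In the remaining case,
\[
|\varphi(t+r)+\varphi(t-r)-2\varphi(t)|\lesssim r^2\rho_0^{-N-1},
\]
and $S$ is even about $\varphi(t)$. Consequently
\[
I\lesssim\min(\rho_0^N/r,\ r/\rho_0)+\rho_0^{N-1}\lesssim r^{(N-1)/(N+1)}=r^\alpha.
\]
The mean of $u$ over a ball is an average of means of $v$ over concentric intervals, so the claim follows. For $t\in K$ and fixed $a<b$ we have $\int_{t+ar}^{t+br}v=O(r^N)$. Thus $u_{x,r}\to0$ weakly at every point of $K\times\R^{n-1}$, and this set may have Hausdorff dimension $n$.
\end{example}

\subsection{Polynomials and Gaussian moments}
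Polynomials are real unless stated otherwise, and $Z(Q)$ is the zero set of $Q$ in $\R^n$. We use three standard facts. See \cite{BCR98} for (A1) and \cite{Ch89} for (A3).
\begin{enumerate}
\item[(A1)] If $Q$ is squarefree, then $\HH^{n-1}(\{Q=0,\nabla Q=0\})=0$.
\item[(A2)] A connected open subset of $\R^n$ remains connected when a relatively closed $\HH^{n-1}$-null set is removed.
\item[(A3)] The regular points of the zero set in $\mathbb C^n$ of an irreducible complex polynomial form a connected manifold, dense in that zero set. An entire function vanishing on the complex zero set of a squarefree polynomial $Q$ is the product of $Q$ and an entire function.
\end{enumerate}

Let $g(y)=(2\pi)^{-n/2}e^{-|y|^2/2}$ and $g_t=t^{-n}g(\cdot/t)$. The symbols $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $\perp$ refer to $L^2(g\,dy)$, in which polynomials are dense. Let $\PP_d$ be the space of polynomials of degree at most $d$. For $|v|\le1$, the function
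\[
F_v(z)=\int e^{z\cdot y}v(y)g(y)\,dy=\sum_{k\ge0}\frac{m_k(z)}{k!},\qquad m_k(z)=\int(z\cdot y)^kv(y)g(y)\,dy,
\]
is entire, and each of its derivatives is bounded on $B_1$ independently of $v$. It vanishes identically only if $v=0$ a.e. For real $z$ we have $F_v(z)=e^{|z|^2/2}(g*v)(z)$.

\section{The Analytic Argument}\label{s:analytic}

In this section we identify the limits of almost balanced pairs. We use them first to find a flat scale, and then to prove that blow-ups are unique.

\subsection{Balanced limits}

\begin{definition}
A sequence of pairs $u^j$, with boundaries $\Gamma^j\ni0$, is \emph{asymptotically balanced} if $\sup\{\delta^j(y,s):y\in\Gamma^j,\ s\le R\}\to0$ for every $R>0$.
\end{definition}

Under \eqref{e:bal}, the sequence $u_{x_j,r_j}$ is asymptotically balanced whenever $x_j\in\Gamma$ and $r_j\to0$.

\begin{lemma}\label{l:limit}
Let $u^j$ be asymptotically balanced and converge weak-$*$ to $v$. Then either $v=0$ and $\Gamma^j\to\R^n$, or $v$ agrees a.e.\ with a balanced pair whose boundary is $\Sigma=\lim\Gamma^j$. In the second case, on each compact subset of $\R^n\setminus\Sigma$ we have $u^j=v$ for large $j$.
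\end{lemma}

\begin{proof}
Along a subsequence, $\Gamma^j$ converges to a closed set $\Sigma$. On a closed ball disjoint from $\Sigma$, $u^j$ is a constant $\pm1$ for large $j$, and hence eventually equals $v$. The mean of $v$ over any ball centered on $\Sigma$ is zero. Thus $\R^n\setminus\Sigma$ is exactly the set of points near which $v=1$ a.e.\ or $v=-1$ a.e. In particular $\Sigma$ does not depend on the subsequence, and $\Sigma=\R^n$ if $v=0$. If $v\ne0$, then $F_v$ is a nonzero analytic function vanishing on $\Sigma$, so $|\Sigma|=0$. The open sets $\{v=\pm1\}\setminus\Sigma$ then fill half of each ball centered on $\Sigma$, and so form a balanced pair with boundary $\Sigma$.
\end{proof}

\begin{definition}
A polynomial $Q$ is \emph{balanced} if $\sign Q$ is a balanced pair with boundary $Z(Q)$, and every entire function vanishing on $Z(Q)$ is the product of $Q$ and an entire function. We let $\CC_d$ be the set of balanced homogeneous polynomials $P$ of degree $d$ with $\|P\|=1$.
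\end{definition}

In particular, a balanced polynomial divides every polynomial that vanishes on its zero set.

\begin{lemma}[Rigidity]\label{l:rigid}
Let $v$ be a balanced pair whose boundary $\Sigma$ lies in $Z(T)$, for a polynomial $T\neq0$. Then $v=\sign Q$ for a balanced polynomial $Q$ dividing $T$. Moreover, every $P\in\CC_d$ is harmonic, and $F_{\sign P}=PH$ with $H$ entire and $H(0)\ne0$. In particular $\sign P\perp\PP_{d-1}$.
\end{lemma}

\begin{proof}
Let $Q$ be the product of the distinct real irreducible factors $q$ of $T$ for which $\HH^{n-1}(\Sigma\cap Z(q))>0$. Such a $q$ is irreducible over $\mathbb C$. Otherwise $q=\pm p\bar p$, so $\nabla q$ vanishes on $Z(q)$, contrary to (A1).

Let $F$ be entire and vanish on $\Sigma$. By (A1), $\Sigma$ has positive measure in some piece of $Z(q)$ which is an analytic graph over a ball of $\R^{n-1}$. So $F$ vanishes on this graph and on its local complexification, which is open in the complex zero set of $q$. By (A3), $F$ vanishes on the whole complex zero set of each $q$, and $F/Q$ is entire.

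We apply this to $F=g_t*v$. If $y\notin\Sigma$, then $(g_t*v)(y)\to\pm1$ as $t\to0$. Hence $Z(Q)\subset\Sigma$. The set $\Sigma\setminus Z(Q)$ is $\HH^{n-1}$-null, while $\Sigma$ disconnects every ball centered on it. By (A2), $\Sigma=Z(Q)$. Near a point of $\Sigma$ where $\nabla Q\ne0$, both $v$ and $\sign Q$ take opposite values on the two sides of $\Sigma$. So $v\sign Q$ extends to a locally constant function on the complement of $\{Q=0,\nabla Q=0\}$, which is connected. Replacing $Q$ by $-Q$ if necessary, we get $v=\sign Q$.

Now let $P\in\CC_d$ and $v=\sign P$. Since $F_v$ vanishes on $Z(P)$, we have $F_v=PH$. Thus $m_k=0$ for $k<d$ and $m_d=d!\,H(0)P$. Because $\langle v,P\rangle>0$, some moment of order $d$ is nonzero, so $H(0)\ne0$. For $d\ge2$,
\[
\Delta m_d(z)=d(d-1)\int|y|^2(z\cdot y)^{d-2}v(y)g(y)\,dy.
\]
As $v$ is homogeneous of degree zero, polar coordinates show that this is a multiple of $m_{d-2}=0$.
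\end{proof}

\begin{lemma}\label{l:compact}
The set $\CC_d$ is compact, and $P\mapsto\sign P$ is continuous from $\CC_d$ to $L^2(g)$. There is $C=C(n,d)$ such that
\begin{equation}\label{e:norm}
\|D\|\le C\sup_{Z(P)\cap B_1}|D|\qquad\text{whenever }P\in\CC_d,\ D\in\PP_d,\ D\perp P.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_j\in\CC_d$ converge to $P$. Then $\sign P_j\to\sign P$ a.e. By Lemmas \ref{l:limit} and \ref{l:rigid}, $\sign P=\sign Q$ a.e.\ for a balanced $Q$ dividing $P$, and $Z(P_j)\to Z(Q)$. Being homogeneous and harmonic, $P$ is orthogonal to $\PP_{d-1}$. Since $\langle P,Q\rangle>0$, $P$ is a positive multiple of $Q$. This proves the first two assertions. If \eqref{e:norm} failed, passing to a limit would give $P\in\CC_d$ and $D\in\PP_d$ with $\|D\|=1$, $D\perp P$ and $D=0$ on $Z(P)\cap B_1$. Then $D$ would vanish on the cone $Z(P)$ and be a scalar multiple of $P$, which is impossible.
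\end{proof}

\subsection{Finding a flat scale}
The next two lemmas are the source of conditions \eqref{e:S} and \eqref{e:E}.

\begin{lemma}\label{l:eigen}
Let $u^j$ be asymptotically balanced and converge weak-$*$ to $\sign P$, where $P\in\CC_d$. Then $\lambda_1(V_i^j(0,1))\to d(d+n-2)$ for $i=1,2$. If $d\ge2$, then $\liminf\varepsilon_n^j(0,1)\ge\sigma_n/(2\pi)$.
\end{lemma}

\begin{proof}
By symmetry take $i=1$. On $U=\{P>0\}\cap\Sph$, $P$ is a positive Dirichlet eigenfunction, so $\lambda_1(U)=d(d+n-2)$. Each compact subset of $U$ eventually lies in $V_1^j$, which gives $\limsup\lambda_1(V_1^j)\le\lambda_1(U)$.

For the lower bound, take $L^2$-normalized almost minimizers $\psi_j\in C_c^\infty(V_1^j)$. Any subsequence has a further subsequence converging weakly in $H^1(\Sph)$ and strongly in $L^2$. The limit $\psi$ vanishes a.e.\ on $\{P<0\}$. This cone has density at least $1/2$ at each point of $\{P\le0\}$, so its trace on the sphere has positive lower density at each point of $\Sph\setminus U$. Hence $\psi$ vanishes at all of its Lebesgue points outside $U$. Quasi-every point is a Lebesgue point of an $H^1$ function, and an $H^1$ function whose precise representative vanishes quasi-everywhere outside $U$ belongs to $H_0^1(U)$ \cite[Chapters 6 and 9]{AH96}. Thus $\psi\in H^1_0(U)$, and $\lambda_1(U)\le\liminf\lambda_1(V_1^j)$.

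Next, $u^j\to\sign P$ a.e.\ on $\Sph$, so $\varepsilon_n^j(0,1)$ converges to the corresponding coefficient of $\sign P$. Fix a unit vector $\nu$ and let $E=\{\xi\in\Sph:\sign P(\xi)\ne\sign(\nu\cdot\xi)\}$. If $d\ge2$, then $\sign P$ is orthogonal to linear functions, so
\[
\fint_{\Sph}|\nu\cdot\xi|=\frac2{\sigma_n}\int_E|\nu\cdot\xi|\le2\Big(\frac{\HH^{n-1}(E)}{n\sigma_n}\Big)^{1/2}.
\]
The left side equals $\int|y_n|g\big/\int|y|g$, which is at least $\sqrt{2/(\pi n)}$. Hence $\HH^{n-1}(E)\ge\sigma_n/(2\pi)$.
\end{proof}

A function may oscillate rapidly and still vary slowly along all spheres with one given center. We now show that it cannot do so for many centers at once.

\begin{lemma}[No mixing]\label{l:nomix}
Let $u^j$ be asymptotically balanced and let $\Lambda<\infty$. Suppose that $\mu^j\le\Lambda$ on $\Gamma^j\times[1,2]$ for all $j$, or that $\varepsilon^j_n\le\sigma_n/7$ on $\Gamma^j\times[1,2]$ for all $j$. Then $u^j$ does not converge weak-$*$ to zero.
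\end{lemma}

\begin{proof}
We first find $c>0$ and a finite set $\mathcal Y\subset C^\infty(\Sph)$ such that
\begin{equation}\label{e:lowmode}
\max_{Y\in\mathcal Y}\Big|\int_{\Sph}u^j(y+t\xi)Y(\xi)\,d\xi\Big|\ge c\qquad\text{for all }j,\ y\in\Gamma^j,\ t\in[1,2].
\end{equation}
In the first case, let $\mathcal K$ consist of the functions $\psi\ge0$ on $\Sph$ with $\int\psi^2=1$ and $\int|\nabla\psi|^2\le\Lambda+1$. This set is compact in $L^2$, so $\int\psi$ has a positive minimum on it. For each $j,y,t$, some $\psi\in\mathcal K$ is supported in a set on which $u^j(y+t\,\cdot)$ is identically $1$ or identically $-1$. In the second case, let $\mathcal K$ be the compact set of functions $\sign(\nu\cdot\xi)$, $|\nu|=1$. One of them has integral at least $5\sigma_n/7$ against $u^j(y+t\,\cdot)$. In both cases, a fine finite net for $\mathcal K$ made of smooth functions gives \eqref{e:lowmode}.

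Suppose $u^j\to0$ weak-$*$, and fix distinct points $y_1,\dots,y_N\in B_1$. By Lemma \ref{l:limit} there are $y_k^j\in\Gamma^j\cap B_1$ with $y_k^j\to y_k$. Along a subsequence, there are $Y_k\in\mathcal Y$ such that the functions
\[
a_k^j(t)=\mathbf 1_{[1,2]}(t)\int_{\Sph}u^j(y_k^j+t\xi)Y_k(\xi)\,d\xi
\]
satisfy $\int(a_k^j)^2\,dt\ge c':=c^2/\#\mathcal Y$. They are uniformly bounded, and they tend weak-$*$ to zero because $u^j$ does. Set
\[
w_k^j(z)=a_k^j(|z-y_k^j|)\,Y_k\Big(\frac{z-y_k^j}{|z-y_k^j|}\Big).
\]
These functions are supported in $B_3$ and bounded independently of $j,k,N$. Also $\int u^jw_k^j\,dz\ge c'$.

We claim that $\int w_k^jw_l^j\,dz\to0$ for $k\ne l$. A thin tube around the line through $y_k$ and $y_l$ contributes arbitrarily little. Off this line, $z\mapsto(|z-y_k|,|z-y_l|)$ is a submersion, and the maps defined with $y_k^j,y_l^j$ converge to it smoothly. Use a partition of unity and complete these maps to local coordinates. The rest of the integral becomes a finite sum of terms
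\[
\iint a_k^j(s)\,a_l^j(t)\,b_j(s,t)\,ds\,dt,
\]
where $b_j$ converges uniformly on $[1,2]^2$. These terms tend to zero, since $a_k^j(s)a_l^j(t)\to0$ weak-$*$ on the square. The claim follows.

The Cauchy--Schwarz inequality now gives
\[
Nc'\le\int u^j\sum_kw_k^j\,dz\le|B_3|^{1/2}\big(CN+o(1)\big)^{1/2}\qquad\text{as }j\to\infty.
\]
This is false when $N$ is large.
\end{proof}

\begin{proposition}\label{p:flatscale}
Given $\Lambda<2n$ and $\eta>0$, there is $\kappa=\kappa(n,\Lambda,\eta)\in(0,1/8)$ with the following property. If a pair satisfies \eqref{e:S} or \eqref{e:E}, and $\delta\le\kappa$ on $\Gamma\times(0,r_0]$, then for each $x\in\Gamma$ there is $r\in[\kappa r_0,r_0]$ with $\Theta(x,r)\le\eta$.
\end{proposition}

\begin{proof}
Suppose that $u^j$ is a counterexample for $\kappa=j^{-2}$, normalized so that $x=0$ and $r_0=j$. Thus $\Theta^j(0,r)>\eta$ for $1/j\le r\le j$. By Lemmas \ref{l:limit} and \ref{l:nomix}, a subsequence converges to a balanced pair $v$ with boundary $\Sigma\ni0$. Let $T$ be the first nonzero homogeneous term in the Taylor series of $F_v$.

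Choose $t_j\to0$ so slowly that $t_j\ge1/j$ and $\Gamma^j\cap B_1$ lies within distance $t_j^2$ of $\Sigma$. Since $F_v=0$ on $\Sigma$, all limit points of the sets $\Gamma^j/t_j$ lie in $Z(T)$. Divisors of $T$ are homogeneous. By Lemmas \ref{l:limit} and \ref{l:rigid}, a subsequence of $u^j(t_j\,\cdot)$ therefore converges to $\sign P$, with $P\in\CC_d$ for some $d$. We have $d(d+n-2)\ge2n$ for $d\ge2$, and $1/(2\pi)>1/7$, so Lemma \ref{l:eigen} forces $d=1$. But then $\Theta^j(0,t_j)\to0$ by Lemma \ref{l:limit}, a contradiction.
\end{proof}

\subsection{The degree and uniqueness of blow-ups}\label{ss:degree}
In this subsection we assume only \eqref{e:bal}. After enlarging $M$, we may assume that it holds for all $r>0$. Constants may depend on $n,\alpha,M$ and $d$. For $x\in\Gamma$, put $F_{x,r}=F_{u_{x,r}}$ and
\[
J_d(x,r)=\max_{Q\in\PP_d,\ \|Q\|=1}\langle u_{x,r},Q\rangle,\qquad
c_d=\frac12\min_{Q\in\PP_d,\ \|Q\|=1}\int|Q|g>0.
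\]
Then $J_d$ is nondecreasing in $d$ and continuous in $r$, and $c_d$ is nonincreasing. Translating the test function $Qg$ gives
\begin{equation}\label{e:lip}
|J_d(x,r)-J_d(y,r)|\le C|x-y|/r.
\end{equation}
We say that $x$ is \emph{$d$-controlled below $r$} if $J_d(x,s)\ge c_d$ for all $0<s\le r$.

By \eqref{e:kernel},
\begin{equation}\label{e:Fsmall}
|F_{x,t}|\le Ct^\alpha\qquad\text{on }\Gamma_{x,t}\cap B_1.
\end{equation}
Let $T^0$ be the Taylor polynomial of $F_{x,t}$ of order $d$ at the origin. Its coefficients are fixed multiples of the moments of $u_{x,t}\,g$, so $\|T^0(\theta\,\cdot)\|\ge c\theta^dJ_d(x,t)$ for $0<\theta\le1$. If $J_d(x,t)>0$, let $T=T^0(\theta\,\cdot)/\|T^0(\theta\,\cdot)\|$. Taylor's formula and \eqref{e:Fsmall} show that this element of $\PP_d$, which has norm one, satisfies
\begin{equation}\label{e:taylor}
|T(y)|\le\frac{C}{J_d(x,t)}\big(t^\alpha\theta^{-d}+\theta|y|^{d+1}\big)\qquad\text{for }y\in\Gamma_{x,\theta t}\cap B_{1/\theta}.
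\end{equation}

\begin{lemma}[Persistence]\label{l:persist}
Given $d\ge1$ and $\eta>0$, there are $\theta_*,r_*\in(0,1)$ such that, if $x\in\Gamma$, $r\le r_*$ and $J_d(x,r)\ge\eta$, then $x$ is $d$-controlled below $\theta_*r$.
\end{lemma}

\begin{proof}
We may assume $\eta\le c_d$. It is enough to obtain $J_d(x,s)\ge c_d$ for $\theta_*^2r\le s\le\theta_*r$, since we can then repeat the argument with $\theta_*r$ in place of $r$. Suppose this fails for $\theta_*=1/j$ and $r_*=j^{-3d/\alpha}$, at a point $x_j$ and a scale $s_j$, for every $j\ge2$. By \eqref{e:taylor}, a subsequence of $\Gamma_{x_j,s_j}$ converges to a subset of $Z(T)$, where $T\in\PP_d$ and $\|T\|=1$. By Lemmas \ref{l:limit} and \ref{l:rigid}, a further subsequence of $u_{x_j,s_j}$ converges to $\sign Q$, with $Q\in\PP_d$ and $\|Q\|=1$. Along it, $\liminf J_d(x_j,s_j)\ge\int|Q|g\ge2c_d$, a contradiction.
\end{proof}

\begin{definition}\label{d:degree}
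The \emph{degree} $d(x)$ of $x\in\Gamma$ is the least $d$ with $\limsup_{r\to0}J_d(x,r)>0$. If there is no such $d$, we set $d(x)=\infty$.
\end{definition}

By \eqref{e:Fsmall}, $J_0(x,r)\le Cr^\alpha$, so $d(x)\ge1$. Lemma \ref{l:persist} and \eqref{e:lip} give the following.

\begin{corollary}\label{c:usc}
If $d(x)\le d<\infty$, there is $r>0$ such that all points of $\Gamma$ near $x$ are $d$-controlled below $r$. In particular, the degree is upper semicontinuous.
\end{corollary}

The next lemma says that a single cone approximates $\Gamma$ on any range of scales, however long, on which the degree does not drop.

\begin{lemma}[Pinching]\label{l:pinch}
Let $d\ge1$ and $\epsilon>0$. The following holds for all sufficiently small $\eta$ and large $L$. Let $x$ be $d$-controlled below $r\le1$, let $0\le\rho\le r/L^2$, and suppose that $J_{d-1}(x,s)<\eta$ for $\rho<s\le r$. Then there is $P\in\CC_d$ such that
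\[
\|u_{x,s}-\sign P\|\le\epsilon\qquad\text{for all }s\in I:=[L\rho,r/L]\setminus\{0\}.
\]
\end{lemma}

\begin{proof}
Put $\kappa=\alpha/(d+1+\alpha)$. For $s\in I$, apply \eqref{e:taylor} with $\theta=(s/r)^\kappa$ and $t=s/\theta$. Here $t\le r$ and $t^\alpha\le\theta^{d+1}$. We obtain $T_s\in\PP_d$ of norm one with
\begin{equation}\label{e:Ts}
|T_s(y)|\le C(s/r)^\kappa(1+|y|^{d+1})\qquad\text{for }y\in\Gamma_{x,s},\ |y|<(r/s)^\kappa.
\end{equation}

\noindent\textbf{Step 1:} One cone at each scale. Fix a small $\tau>0$. We claim that, if $\eta$ is small and $L$ is large, then for each $s\in I$ there is $P_s\in\CC_d$ such that, after changing the sign of $T_s$ if necessary,
\begin{equation}\label{e:Ps}
\|T_s-P_s\|+\|u_{x,s}-\sign P_s\|+\sup_{Z(P_s)\cap B_1}\dist(\cdot,\Gamma_{x,s})\le\tau.
\end{equation}
If not, take counterexamples with $\eta_j\to0$ and $L_j\to\infty$. Then $s_j\to0$. By \eqref{e:Ts} and Lemmas \ref{l:limit} and \ref{l:rigid}, along a subsequence we have $T_{s_j}\to T$, $u_{x_j,s_j}\to\sign Q$ a.e.\ and $\Gamma_{x_j,s_j}\to Z(Q)$, where $Q$ is balanced, has norm one and divides $T$. For each fixed $t>0$ and large $j$ we have $J_{d-1}(x_j,ts_j)<\eta_j$, so $\sign Q(t\,\cdot)\perp\PP_{d-1}$. Letting $t\to0$ gives $\sign Q'\perp\PP_{d-1}$, where $Q'$ is the nonzero homogeneous part of $Q$ of lowest degree. Since $\langle\sign Q',Q'\rangle>0$, that degree is $d$. Hence $Q\in\CC_d$ and $T=\pm Q$, a contradiction.

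\medskip
\noindent\textbf{Step 2:} Comparison of scales. Multiply $T_s$ by a factor $1+O(\tau)$ so that its homogeneous part $\widehat T_s$ of degree $d$ has norm one. Then $T_s$ and $\widehat T_s$ are within $C\tau$ of $P_s$. Let $s$ and $s'=bs$ belong to $I$, with $1/2\le b\le1$. Choose $a\in\R$ so that
\[
D=b^{-d}T_s(b\,\cdot)-aT_{s'}
\]
is orthogonal to $P_{s'}$. Then $|a|\le C$, and \eqref{e:Ts} gives $|D|\le C(s/r)^\kappa$ on $\Gamma_{x,s'}\cap B_2$. By \eqref{e:norm} and \eqref{e:Ps},
\[
\|D\|\le C(s/r)^\kappa+C\tau\|D\|.
\]
We absorb the last term and take the parts of degree $d$. This gives $\|\widehat T_s-a\widehat T_{s'}\|\le C(s/r)^\kappa$, and hence $\big||a|-1\big|\le C(s/r)^\kappa$.

The function $u_{x,s'}=u_{x,s}(b\,\cdot)$ is within $C\tau$ of both $\sign P_s$ and $\sign P_{s'}$. Its inner products with $\widehat T_s$ and $\widehat T_{s'}$ are therefore both at least $c_d$, which forces $a>0$ when $L$ is large. Thus $\|\widehat T_s-\widehat T_{s'}\|\le C(s/r)^\kappa$. Summing over dyadic scales, we find
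\[
\|P_s-P_{r/L}\|\le C\tau+CL^{-\kappa}\qquad\text{for all }s\in I.
\]
The map $P\mapsto\sign P$ is uniformly continuous on $\CC_d$. So the lemma holds with $P=P_{r/L}$, if we first take $\tau$ small and then take $\eta$ small and $L$ large.
\end{proof}

\begin{proposition}\label{p:unique}
If $d(x)=d<\infty$, there is $P_x\in\CC_d$ such that $u_{x,s}\to\sign P_x$ in $L^2(g)$ as $s\to0$. For every $\beta\in(0,\alpha)$, $\sup_{\Gamma_{x,s}\cap B_2}|P_x|=O(s^\beta)$.
\end{proposition}

\begin{proof}
We have $J_{d-1}(x,s)\to0$. So for every $\epsilon$, Lemma \ref{l:pinch} applies with $\rho=0$ and $r$ small. Thus $u_{x,s}$ is Cauchy as $s\to0$. By Lemma \ref{l:compact} its limit is $\sign P$ for some $P=P_x\in\CC_d$, and $\Gamma_{x,s}\to Z(P)$ by Lemma \ref{l:limit}.

For the rate, we allow constants to depend on $x$ and $\beta$. Put $\kappa=(\alpha-\beta)/(\alpha+d)$, and fix $N\ge d$ with $\kappa(N+1-d)\ge\beta$. In the homogeneous polynomials of each degree $k\le N$, choose a linear complement to the multiples of $P$. Let $\mathcal N$ be the sum of these complements. Then $\mathcal N$ is invariant under dilations, and
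\[
\PP_N=P\,\PP_{N-d}\oplus\mathcal N.
\]
For a smooth $f$, let $\Pi f$ be the first component of its Taylor polynomial of order $N$. By Lemma \ref{l:rigid}, $F_{x,t}\to PH$ with all derivatives, where $H(0)\ne0$. The map $G\mapsto\Pi(GPH)$ is an isomorphism from $\PP_{N-d}$ onto $P\,\PP_{N-d}$. So for small $t$ there are uniformly bounded $G_t\in\PP_{N-d}$ with $\Pi(G_tF_{x,t})=P$. That is,
\[
G_tF_{x,t}=P+\widetilde R_t+O(|z|^{N+1})\quad\text{on }B_1,\qquad\widetilde R_t\in\mathcal N.
\]
Given a small $s$, put $\theta=s^\kappa$, $t=s/\theta$ and $R_s=\theta^{-d}\widetilde R_t(\theta\,\cdot)\in\mathcal N$. By \eqref{e:Fsmall},
\begin{equation}\label{e:PR}
|P+R_s|\le C\big(t^\alpha\theta^{-d}+\theta^{N+1-d}\big)\le Cs^\beta\qquad\text{on }\Gamma_{x,s}\cap B_2.
\end{equation}

No nonzero element of $\mathcal N$ vanishes on $Z(P)\cap B_1$. Since $\Gamma_{x,s}\to Z(P)$, it follows that $\|R\|\le C\sup_{\Gamma_{x,s}\cap B_2}|R|$ for all $R\in\mathcal N$ and all small $s$. With \eqref{e:PR}, this gives $R_s\to0$ and $\|R_{s/2}-2^dR_s(\cdot/2)\|\le Cs^\beta$. The homogeneous parts of degree $k$ therefore satisfy
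\[
R^{(k)}_{s/2}=2^{d-k}R_s^{(k)}+O(s^\beta).
\]
If $k>d$, then $2^{d-k}<2^{-\beta}$, and iteration from a fixed scale gives $R_s^{(k)}=O(s^\beta)$. If $k\le d$, then $\|R_s^{(k)}\|\le\|R_{s/2}^{(k)}\|+Cs^\beta$, and iteration gives the same bound because $R_s\to0$. Inserting this in \eqref{e:PR} finishes the proof.
\end{proof}

\section{The Geometric Argument}\label{s:geometric}

We now pass from one flat scale to all smaller scales, and we count the balls in which $\Gamma$ is not flat. The theorems are then assembled from these results.

\subsection{Improvement of flatness}

\begin{lemma}\label{l:improve}
Given $\gamma\in(0,1)$, there are $\eta_0,\delta_1,C>0$, depending only on $n$ and $\gamma$, with the following property. Suppose $\delta(y,s)\le\omega(s)\le\delta_1$ for $y\in\Gamma$ and $s\le r$, where $\omega$ is a $\gamma$-modulus. If $x\in\Gamma$ and $\Theta(x,r)\le\eta_0$, then
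\[
\Theta(x,s)\le C\big(\omega(s)+(s/r)^\gamma\big)\qquad\text{for all }s\le r.
\]
\end{lemma}

\begin{proof}
We first find $C_0=C_0(n)$ such that, for $0<\theta<1/4$,
\begin{equation}\label{e:onestep}
\Theta(x,\theta r)\le C_0\theta\,\Theta(x,r)+C_0\theta^{-1}\omega(r),
\end{equation}
provided that $\eta:=\Theta(x,r)\le\eta_0(n,\theta)$. Write $\omega_0=\omega(r)$, and normalize so that $x=0$, $r=1$ and $\nu=e_n$ in \eqref{e:Theta}.

Fix a smooth, radially nonincreasing $\phi$ of integral one which is positive exactly on $B_{1/2}$. The convolution of $\phi$ with $\sign y_n$ has the form $h(y_n)$, where $h$ is smooth and odd, and $h'>0$ on $(-1/2,1/2)$. In $B_1$, the functions $u$ and $\sign y_n$ differ only where $|y_n|\le\eta$. Hence
\[
\|\phi*u-h(y_n)\|_{C^2(B_{1/4})}\le C\eta.
\]
For small $\eta$, the function $f=h^{-1}\circ(\phi*u)$ is therefore defined on $B_{1/4}$. By the last estimate and \eqref{e:kernel},
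\[
\|f-y_n\|_{C^2(B_{1/4})}\le C\eta,\qquad |f|\le C\omega_0\quad\text{on }\Gamma\cap B_{1/4}.
\]
Let $\nu'=\nabla f(0)/|\nabla f(0)|$, so that $|\nu'-e_n|\le C\eta$. Since $0\in\Gamma$, Taylor's formula gives
\[
|y\cdot\nu'|\le C\omega_0+C\eta\theta^2=:\kappa\theta\qquad\text{for }y\in\Gamma\cap B_\theta.
\]
If $\kappa\ge1/2$, then $\Theta(0,\theta)\le1\le2\kappa$. Otherwise, the sets $\{y\in B_\theta:\pm y\cdot\nu'>\kappa\theta\}$ are connected, miss $\Gamma$, and contain $\pm\frac34\theta\nu'$. These two points lie in $\Omega_1$ and $\Omega_2$, respectively, when $\eta_0$ is small compared with $\theta$. So $\Theta(0,\theta)\le\kappa$. This proves \eqref{e:onestep}.

Fix $\theta$ with $C_0\theta\le\theta^\gamma/2$, and take $\delta_1=\min\{1/8,\ \theta\eta_0/(2C_0)\}$. By induction, the numbers $\Theta_k=\Theta(x,\theta^kr)$ are at most $\eta_0$ and satisfy
\[
\Theta_{k+1}\le\tfrac12\theta^\gamma\Theta_k+C_0\theta^{-1}\omega(\theta^kr).
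\]
Since $\theta^\gamma\omega(\theta^kr)\le\omega(\theta^{k+1}r)$, a second induction gives $\Theta_k\le\theta^{k\gamma}+2C_0\theta^{-1-\gamma}\omega(\theta^kr)$. For intermediate scales, use $s\Theta(x,s)\le t\Theta(x,t)$, valid for $s\le t$.
\end{proof}

The passage from flatness to a graph is standard; compare \cite[Proposition 9.1]{DKT01}. It is short in our two-sided setting.

\begin{lemma}\label{l:graph}
Let $x\in\Gamma$, and suppose $\Theta(y,s)\le C_1(s/r)^\alpha$ for all $y\in\Gamma\cap B(x,r)$ and $s\le r$. Then in $B(x,cr)$, where $c=c(n,\alpha,C_1)$, the set $\Gamma$ coincides with the graph of a $C^{1,\alpha}$ function with gradient at most one.
\end{lemma}

\begin{proof}
Let $\nu(y,s)$ realize $\Theta(y,s)$. Suppose that $y,y'\in\Gamma$, $B(y',s')\subset B(y,s)$ and $s'\ge s/2$. Write $\nu,\nu'$ for the two normals. If they differ, test \eqref{e:Theta} for both balls at the point $y'+\frac{s'}2\frac{\nu'-\nu}{|\nu'-\nu|}$, which cannot lie in both $\Omega_1$ and $\Omega_2$. This gives $|\nu-\nu'|\le C(\Theta(y,s)+\Theta(y',s'))$. Hence $\nu(y,s)$ has a limit $\nu(y)$ as $s\to0$, with error $C(s/r)^\alpha$. For distinct $y,y'\in\Gamma\cap B(x,r/8)$ we obtain
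\[
|\nu(y)-\nu(y')|+\frac{|(y'-y)\cdot\nu(y)|}{|y'-y|}\le C\Big(\frac{|y-y'|}r\Big)^\alpha.
\]
Consider a cylinder about $x$ with axis $\nu(x)$, whose radius and height are a small multiple of $r$. By the last estimate, each segment crossing it parallel to the axis meets $\Gamma$ at most once. It meets $\Gamma$ at least once, because its endpoints lie in $\Omega_1$ and $\Omega_2$. The same estimate shows that the resulting graph is differentiable, with $\alpha$-H\"older unit normal $\nu$ close to $\nu(x)$.
\end{proof}

\subsection{The singular set}\label{ss:singular}
We return to the assumptions and notation of Section \ref{ss:degree}. Define
\[
\Sing_\rho=\{x\in\Gamma:J_1(x,\rho)<c_1\}.
\]
By Lemma \ref{l:persist}, $\Gamma\setminus\Gamma_1\subset\Sing_\rho$ for all sufficiently small $\rho$.

\begin{corollary}\label{c:reg}
There is $c>0$ such that, if $r\le c$ and $x\in\Gamma\setminus\Sing_r$, then $\Gamma$ coincides in $B(x,cr)$ with a $C^{1,\alpha}$ graph with gradient at most one.
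\end{corollary}

\begin{proof}
By \eqref{e:lip}, $J_1(y,r)\ge c_1/2$ for $y\in\Gamma\cap B(x,c'r)$. By \eqref{e:taylor}, an affine function of norm one is $O(\theta+r^\alpha/\theta)$ on $\Gamma_{y,\theta r}\cap B_1$. If $\theta$ and then $r$ are small, this set lies in a thin slab centered at the origin. The function $u_{y,\theta r}$ is constant on each of the two remaining parts of $B_1$. The two values are opposite because $\delta(y,\theta r)$ is small. Thus $\Theta(y,\theta r)\le\eta_0$. Apply Lemma \ref{l:improve}, with $\gamma=\alpha$ and $\omega(s)=Ms^\alpha$, and then Lemma \ref{l:graph}.
\end{proof}

For $P\in\CC_d$ with $d\ge2$, let $W(P)=\{e\in\R^n:e\cdot\nabla P\equiv0\}$. A harmonic polynomial of one variable is affine, so $\dim W(P)\le n-2$. Let $\pi_P$ be the orthogonal projection onto $W(P)$.

\begin{lemma}[Cone splitting]\label{l:split}
For $d\ge2$ and $P\in\CC_d$ there is $\epsilon_P\in(0,1)$ with the following property. Let $x,y\in\Gamma$, $0<s=|x-y|\le\epsilon_P$, and $\|u_{x,s}-\sign P\|\le\epsilon_P$. Suppose that either
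\begin{enumerate}
\item[(a)] $\|u_{y,s}-\sign P\|\le\epsilon_P$, or
\item[(b)] $\dim W(P)=n-2$ and $y\in\Sing_\rho$ for some $\rho\le\epsilon_Ps$.
\end{enumerate}
Then $|\pi_P(x-y)|\ge s/2$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\epsilon_P=1/j$. We may assume that $(y_j-x_j)/s_j\to e\notin W(P)$, and that the same alternative holds for all $j$. By Lemma \ref{l:limit}, $\Gamma_{x_j,s_j}\to Z(P)$, and so $P(e)=0$.

In case (a), also $\Gamma_{y_j,s_j}\to Z(P)$, so $Z(P)-e=Z(P)$. Thus $P$ divides $P(\cdot+e)$. The two polynomials have the same leading part, so they are equal, and $e\in W(P)$. This is a contradiction.

In case (b), $P$ is a homogeneous harmonic polynomial in the two variables of $W(P)^\perp$, so $\nabla P(e)\ne0$. As $t\to0$, $\sign P(e+t\,\cdot)$ converges to the sign of a nonzero linear function. Hence there is a fixed $t>0$ with $J_1(y_j,ts_j)\ge c_1$ for large $j$. Since $s_j\to0$ and $\rho_j/s_j\to0$, Lemma \ref{l:persist} gives $y_j\notin\Sing_{\rho_j}$, again a contradiction.
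\end{proof}

\begin{proposition}\label{p:count}
For each $d\ge1$ there are $C_d,R_d>0$ with the following property. Let $0<\rho\le r\le R_d$. Let $A\subset\Sing_\rho$ be $\rho$-separated, with $\diam A\le r$, and suppose that each point of $A$ is $d$-controlled below $r$. Then $\#A\le C_d(r/\rho)^{n-2}$.
\end{proposition}

\begin{proof}
For $d=1$ the set $A$ is empty. Let $d\ge2$, and assume the statement for $d-1$.

By Lemma \ref{l:compact}, there are $P_1,\dots,P_m\in\CC_d$ such that the balls in $L^2(g)$ with centers $\sign P_k$ and radii $\epsilon_{P_k}/2$ cover $\{\sign P:P\in\CC_d\}$. Let $\epsilon=\min_k\epsilon_{P_k}/2$. Take $\eta\le c_{d-1}$ and $L\ge1/\epsilon$ as in Lemma \ref{l:pinch}. Let $\theta_*,r_*$ be given by Lemma \ref{l:persist} for $d-1$ and $\eta/2$, and put $R_d=\min\{\epsilon,r_*,R_{d-1}\}$. The constants below may depend on these choices. For $x\in A$, define the scale at which the degree drops by
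\[
r_x=\max\big(\{\rho\}\cup\{s\in[\rho,r]:J_{d-1}(x,s)\ge\eta\}\big).
\]

If $\rho\le t\le r$ and $B$ is a ball of radius at most $2L^2t$, then
\begin{equation}\label{e:local}
\#\{x\in A\cap B:r_x\ge t\}\le C(t/\rho)^{n-2}.
\end{equation}
When $\theta_*t<\rho$, this follows from separation. Otherwise each point counted has $r_x>\rho$, so $J_{d-1}(x,r_x)\ge\eta$, and $x$ is $(d-1)$-controlled below $\theta_*t$. We cut $B$ into boundedly many pieces of diameter at most $\theta_*t$ and use the induction hypothesis.

If $r/L^2\le\rho$, then $\#A\le C$. If not, \eqref{e:local} accounts for the points with $r_x\ge r/L^2$, and we discard them. Lemma \ref{l:pinch} applies at each remaining point, with $r_x$ in place of $\rho$. After splitting $A$ into boundedly many subsets, we may assume that $\diam A\le r/L$ and that, for a single $P\in\{P_1,\dots,P_m\}$,
\[
\|u_{x,s}-\sign P\|\le\epsilon_P\qquad\text{for all }x\in A,\ Lr_x\le s\le r/L.
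\]

\noindent\textbf{Case 1:} $\dim W(P)\le n-3$. For $t=2^k\rho\le r$, $k\geq 0$, let $A_t=\{x\in A:t\le r_x<2t\}$. By Lemma \ref{l:split}(a), $\pi_P$ maps a maximal $2Lt$-separated subset of $A_t$ injectively onto an $Lt$-separated subset of $W(P)$. So $A_t$ is covered by $C(r/t)^{n-3}$ balls of radius $2Lt$. By \eqref{e:local},
\[
\#A_t\le C(r/t)^{n-3}(t/\rho)^{n-2}=C\,\frac tr\,(r/\rho)^{n-2}.
\]
Summing over $k$ gives the result.

\medskip
\noindent\textbf{Case 2:} $\dim W(P)=n-2$. We select $x_1,x_2,\dots\in A$ successively and write $t_i=r_{x_i}$. The point $x_i$ minimizes $r_x$ over $A\setminus\bigcup_{l<i}B(x_l,Lt_l)$, and we stop when this set is empty. The numbers $t_i$ are nondecreasing. If $B(x_i,Lt_i)$ is the first ball that contains $x\in A$, then $r_x\ge t_i$. Therefore \eqref{e:local} gives
\begin{equation}\label{e:sum}
\#A\le C\sum_i(t_i/\rho)^{n-2}.
\end{equation}

Let $i<j$. Since $|x_i-x_j|\ge Lt_i\ge\rho/\epsilon_P$, Lemma \ref{l:split}(b) gives $|\pi_P(x_i-x_j)|\ge|x_i-x_j|/2$. We claim that also $|x_i-x_j|\ge ct_j$. This is clear if $t_i\ge\theta_*t_j$. If $t_i<\theta_*t_j$, then $t_j>\rho$, so $J_{d-1}(x_j,t_j)\ge\eta$. On the other hand $J_{d-1}(x_i,\theta_*t_j)<\eta\le c_{d-1}$, so Lemma \ref{l:persist} gives $J_{d-1}(x_i,t_j)<\eta/2$. The claim now follows from \eqref{e:lip}.

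The balls in $W(P)$ with centers $\pi_Px_i$ and radii $ct_i/4$ are thus disjoint, and they lie in a ball of radius $Cr$. Hence $\sum_it_i^{n-2}\le Cr^{n-2}$. (For $n=2$, there is at most one point $x_i$.) Together with \eqref{e:sum}, this completes the induction.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Take $\eta_0,\delta_1$ from Lemma \ref{l:improve}, and $\kappa$ from Proposition \ref{p:flatscale} with $\eta=\eta_0$. Let $\delta_0=\min\{\kappa,\delta_1\}$. For each $x\in\Gamma$ there is $r_1\in[\kappa r_0,r_0]$ with $\Theta(x,r_1)\le\eta_0$. Lemma \ref{l:improve} gives the estimate for $r\le r_1$. For $r>r_1$ it follows from $\Theta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:structure}]
Let $d(x)$ be as in Definition \ref{d:degree}. It is upper semicontinuous by Corollary \ref{c:usc}. Part (i) follows from Proposition \ref{p:unique} and Lemmas \ref{l:limit}, \ref{l:rigid} and \ref{l:eigen}.

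\emph{Part (iv).} Polynomials are dense in $L^2(g)$, so $d(x)=\infty$ exactly when $u_{x,r}\to0$ weak-$*$. Lemma \ref{l:nomix} excludes this when $\mu$ is bounded. The corkscrew condition excludes it because Lemma \ref{l:limit} would give $\Gamma_{x,r}\to\R^n$.

\emph{Part (ii).} The set $\Gamma_1$ is open by semicontinuity. It is a $C^{1,\alpha}$-manifold by Corollaries \ref{c:usc} and \ref{c:reg}. Since $|\Gamma|=0$, the points of $\Gamma$ which lie on the boundary of a ball disjoint from $\Gamma$ are dense in $\Gamma$. At such a point $x$, any weak limit of $u_{x,r}$ equals $\pm1$ on a half-space whose boundary contains the origin. By balance it equals $\mp1$ a.e.\ on the opposite half-space, so $d(x)=1$.

\emph{Part (iii).} We first show that, for each $d\ge2$ and $0\le k\le n-2$, the set
\begin{equation}\label{e:strata}
\{x\in\Gamma_d:\dim W(P_x)\le k\}
\end{equation}
is covered by countably many $k$-dimensional Lipschitz graphs. Among the $P\in\CC_d$ with $\dim W(P)\le k$, choose countably many $P_l$ such that every such $P$ satisfies $\|\sign P-\sign P_l\|<\epsilon_{P_l}$ for some $l$. Then \eqref{e:strata} is covered by the sets
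\[
E_{l,m}=\{x\in\Gamma:\|u_{x,s}-\sign P_l\|\le\epsilon_{P_l}\text{ for all }s\le1/m\}.
\]
By Lemma \ref{l:split}(a), each subset of $E_{l,m}$ of small enough diameter lies on a Lipschitz graph over $W(P_l)$. This proves the claim, and $k=n-2$ gives the first assertion of (iii).

Let $K\subset\Gamma\setminus\Gamma_\infty$ be compact. By Corollary \ref{c:usc}, there are $d$ and $r_1>0$ such that all points of $K$ are $d$-controlled below $r_1$. It suffices to consider small $r$. Proposition \ref{p:count} shows that $\Sing_\rho\cap K\cap B(x,r)$ is covered by $C(r/\rho)^{n-2}$ balls of radius $\rho$. As $\Sing\subset\Sing_\rho$, this is the required covering.

For $y\in\Gamma_1\cap K\cap B(x,r)$, let $k(y)\ge0$ be the first integer $k$ with $y\notin\Sing_{2^{-k}r}$. By the covering estimate, the set where $k(y)=k$ is covered by $C2^{k(n-2)}$ balls of radius $c2^{-k}r$ centered in that set. Corollary \ref{c:reg} applies in each of them. Since $\HH^{n-1}(\Sing)=0$, we obtain
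\[
\HH^{n-1}(K\cap B(x,r))\le C\sum_{k\ge0}2^{k(n-2)}(2^{-k}r)^{n-1}\le Cr^{n-1}.
\]

\emph{Part (v).} A uniform domain satisfies the corkscrew condition, so $\Gamma_\infty=\emptyset$. Let $x\in\Sing$ and $P=P_x$. For small $r$, two given points of $\{P>0\}$ are joined in $(\Omega_1-x)/r$ by curves of bounded length which stay a fixed distance from $\Gamma_{x,r}$. Passing to the limit, we see that $\{P>0\}$ is connected. In view of \eqref{e:strata}, it remains to exclude $\dim W(P)\ge n-3$.

Suppose this inequality holds. By (A1) and (A2), there are points $y\in Z(P)$ with $\nabla P(y)\ne0$. At such a point, the mean of $\sign P$ over $B(y,r)$ is $c(n)\mathsf H(y)r+o(r)$, where $\mathsf H$ is the mean curvature of $Z(P)$ and $c(n)\ne0$. Thus $\mathsf H(y)=0$. Moreover $y\notin W(P)$, since $\nabla P$ vanishes on $W(P)$. The kernel of the second fundamental form contains $W(P)\oplus\R y$, so this form has rank at most one. Being trace free, it vanishes. Hence $Z(P)$ contains an open piece of a hyperplane through the origin, and therefore the whole hyperplane. The connected cone $\{P>0\}$ lies on one side of it and fills half of $B_1$. So $\sign P$ agrees a.e.\ with the sign of a linear function. This contradicts $\sign P\perp\PP_1$.
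\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:main}]
Decrease $r_0$ so that $Mr_0^\alpha\le\delta_0$. By Lemma \ref{l:basic}, $\Omega_2=\R^n\setminus\overline{\Omega_1}$ and $\partial\Omega_1=\partial\Omega_2$. Theorem \ref{t:flat}, with $\gamma=\alpha$ and $\omega(r)=Mr^\alpha$, gives $\Theta(x,r)\le C(r/r_0)^\alpha$ on $\Gamma\times(0,r_0]$. Lemma \ref{l:graph} now proves Theorem \ref{t:main}.

Under either hypothesis of Corollary \ref{c:main}, Lemma \ref{l:compare} gives \eqref{e:bal}. After decreasing $r_0$, the bound on $\lambda$ gives \eqref{e:S} with $\Lambda=n$, and the bound on $\varepsilon_n$ gives \eqref{e:E}. So Theorem \ref{t:main} applies. The converse for compact $\Gamma$ is Example \ref{ex:exp}.
\end{proof}

\end{document}
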